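# Solitary waves with exponentially long shock-free lifespan for the compressible Euler equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Computations indicate that a gas with periodic entropy carries solitary waves that do not break, although its equations contain no dispersive term. We prove that for every smooth nonconstant periodic entropy there are localized pulses of amplitude $\varepsilon^2$ and width $1/\varepsilon$ that travel without shocks, and with exponentially small change of form, for a time $e^{c/\varepsilon}$. With constant entropy such pulses break at time $O(\varepsilon^{-3})$. The pulses are stable up to time $T$ under perturbations polynomially small in $1/T$, and a restriction of this form is necessary. The existence and stability results also cover shallow water over a periodic bottom.

## 1. Introduction

### The problem and previous results

Classical solutions of the one-dimensional Euler equations in Lagrangian coordinates satisfy
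$$\partial_t\,v(p,S(x))-u_x=0,\qquad u_t+p_x=0, \tag{E}$$
where $S$ is the entropy. We take a polytropic gas, $v=p^{-1/\gamma_0}e^{S}$ with $\gamma_0>1$. If $S$ is constant, a pulse of amplitude $\varepsilon^2$ and width $1/\varepsilon$ breaks at time $O(\varepsilon^{-3})$ (Lax [L]).

LeVeque and Yong [LY] discovered numerically that in a periodic medium such pulses can become solitary waves. Ketcheson and Russo [KR] found the same for (E) with periodic $S$, and gave evidence that the waves persist without shocks. Ketcheson, Lóczi and Russo [KLR] observed it for shallow water. These works rest on formal homogenization and computation. The problem is to prove that the hyperbolic equations themselves have such long-lived, shock-free solitary waves.

The closest rigorous results I know are the following.

- Temple and Young [TY] construct shock-free solutions of (E) for generic entropy profiles. Their solutions are periodic in space and time, so they are not localized.
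- The KdV approximation has been justified on the time scale $\varepsilon^{-3}$ for other periodic models: polyatomic lattices [GMWZ] and a Boussinesq equation [BDS].
- Modulated pulses have been constructed on long finite domains for a semilinear wave equation in a periodic medium [DPS], and for constant-coefficient quasilinear Klein–Gordon equations [GS]. These equations have a dispersive term.

I know of no earlier theorem giving solitary waves of (E) beyond the breaking scale $\varepsilon^{-3}$.

### Results

Let $\mathbb T=\mathbb R/\mathbb Z$. We consider
$$\partial_t\nabla_UW(x,U)+J\partial_xU=0,\qquad J=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad x\in\mathbb R. \tag{1}$$
Here $W$ is real and smooth near $\mathbb T\times\{0\}$, and
$$W=\tfrac12\big(a(x)U_1^2+d(x)U_2^2\big)+\sum_{|j|\ge3}W_j(x)U^j,\qquad a,d>0,\qquad \|W_j\|_{C^4}\le C^{|j|}.$$
Take a multiple of $\int d\,dx$ as the new space variable, rescale $t$, and rescale $(U_1,U_2)\mapsto(cU_1,U_2/c)$. We may then assume $d=1$ and $\int_{\mathbb T}a=1$.

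Let $\alpha$ be the mean-zero primitive of $a-1$, and set
$$A_0=\operatorname{diag}(a,1),\quad e=\tfrac1{\sqrt2}(1,1),\quad \beta=\tfrac12\int_{\mathbb T}\alpha^2,\quad b=\tfrac12\int_{\mathbb T}D_U^3W(x,0)[e,e,e]\,dx.$$
Our only further hypothesis is
$$a\text{ is not constant, and }b\neq0. \tag{H}$$

**Euler.** Take $U=(p-p_*,u)$ with $p_*>0$, and
$$W=\tfrac12u^2+\int_{p_*}^p\big(v(p_*,S)-v(q,S)\big)\,dq.$$
Since $v_{pp}>0$, (H) holds for every smooth nonconstant periodic $S$.

**Shallow water.** Let $W$ be the Legendre transform in $(\zeta,u)$ of $\frac12(h(x)+\zeta)u^2+\frac12g\zeta^2$. Before normalization, $a=1/g$, $d=1/h$, and the cubic term is $-U_1U_2^2/(2gh^2)$. So (H) holds for every smooth nonconstant periodic depth $h>0$.

Write $\langle y\rangle=(1+y^2)^{1/2}$, and put
$$\sigma=1-\varepsilon^2,\qquad Q(y)=-\frac{3}{2b}\operatorname{sech}^2\frac{y}{2\sqrt\beta},\qquad\text{so that}\quad Q-\beta Q''+bQ^2=0.$$

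**Theorem 1.** Assume (H). There are $c,C,\varepsilon_0>0$ and, for $0<\varepsilon<\varepsilon_0$, functions
$$U^\varepsilon(x,t)=\varepsilon^2f_\varepsilon\big(x,\varepsilon(t-\sigma x)\big),\qquad \lim_{\varepsilon\to0}\ \sup_{\mathbb T\times\mathbb R}\langle y\rangle^8|f_\varepsilon(x,y)-Q(y)e|=0,$$
with the following property. If
$$1\le T\le e^{c/\varepsilon}\quad\text{and}\quad \eta_0:=\|U_0-U^\varepsilon(\cdot,0)\|_{H^2(\mathbb R)}\le cT^{-20},$$
then (1) has a unique solution $U\in C([0,T];H^2)\cap C^1([0,T];H^1)$ with datum $U_0$, and
$$\sup_{0\le t\le T}\|U(t)-U^\varepsilon(t)\|_{H^2}\le CT^{10}\eta_0+e^{-c/\varepsilon}.$$

In particular, take $T=e^{c/\varepsilon}$. An open set of data, containing elements of $C_c^\infty$, gives $C^1$ solutions that stay within $Ce^{-c/\varepsilon}$ of the solitary wave $U^\varepsilon$ up to that time. No nonresonance, symmetry or small-contrast condition is imposed on the medium.

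The radius of the neighbourhood has to shrink like a power of $1/T$. Fix a small $r_0>0$. The *lifespan* of a datum is the supremum of the times up to which it has an $H^2$ solution with $|U|\le r_0$.

**Theorem 2.** For (E), every small $\varepsilon$ and every small $\eta>0$, there is $U_0\in C_c^\infty$ with $\|U_0-U^\varepsilon(\cdot,0)\|_{H^2}\le C\eta$ and lifespan at most $C\eta^{-4}$.

We do not prove persistence for infinite time or the emergence of solitary waves from general data, and we do not treat discontinuous media. The exponents are not optimized.

### Method

The starting point is Mashkin's *virtual solitary manifold* [M], introduced for the forced sine-Gordon equation. One deforms the soliton family by the implicit function theorem, with an auxiliary unknown, into a family that solves the equation to very high order. One then measures the solution from the deformed family.

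Here the time translates of the $U^\varepsilon$ form such a manifold, deformed from the KdV solitons. A frequency cutoff replaces Mashkin's finite iteration and makes the residual exponentially small.

His Lyapunov functional has no coercive analogue here, because the pulse is faster than long sound waves. We use three other estimates:

- a comparison with KdV at low frequency, in the spirit of Pego–Weinstein [PW] and Friesecke–Pego [FP];
- conservation of wave action at the remaining frequencies;
- a ghost weight, as in Alinhac [A], for the highest derivatives.

Throughout, $\varepsilon$ is small, and implicit constants do not depend on $\varepsilon$, on $T$, or on the parameters $\gamma,\nu$ introduced below.

## 2. The Bloch operator

On $\mathfrak h=L^2(\mathbb T;\mathbb C^2)$ define
$$H(\kappa)=A_0^{-1}J(\kappa+i\partial_x),\qquad R(z,\kappa)=z\,(z-iH(\kappa))^{-1}A_0^{-1}.$$
For real $\kappa$, $H(\kappa)$ is self-adjoint for the product $(A_0\cdot,\cdot)_{\mathfrak h}$ and has compact resolvent. Its spectrum is $2\pi$-periodic in $\kappa$, and contains $0$ only if $\kappa\in2\pi\mathbb Z$.

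The kernel of $H(0)$ consists of the constants, and the first-order perturbation on this kernel is $\kappa J$. Also, $H(\kappa)$ anticommutes with $\operatorname{diag}(1,-1)$, and complex conjugation sends it to $-H(-\kappa)$. By Rellich's analytic perturbation theorem, the two small eigenvalues are $\pm\omega(\kappa)$, with $\omega$ odd and analytic and $\omega'(0)=1$. For small $z,\kappa$,
$$R(z,\kappa)=\frac{z}{z-i\omega(\kappa)}E_+(\kappa)+\frac{z}{z+i\omega(\kappa)}E_-(\kappa)+R_1(z,\kappa). \tag{2}$$
The operators $E_\pm,R_1$ are analytic in their arguments and bounded on each $H^j(\mathbb T)$. Moreover $E_+(0)f=Ef:=e\int_{\mathbb T}e\cdot f$.

We claim that
$$\omega(\kappa)=\kappa-\beta\kappa^3+O(\kappa^5). \tag{3}$$
Let $q$ be the second component of the eigenfunction divided by the first. It is periodic, close to $1$, and satisfies $q'=i\omega(q^2-a)$ and $\kappa=\omega\int_{\mathbb T}q$. Expand $q=1+\omega q_1+\omega^2q_2+\cdots$ and use $\int_{\mathbb T} q^2=1$. This gives $q_1=-i\alpha$ and $\int_{\mathbb T} q_2=\beta$, proving (3). By (H), $\beta>0$.

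Fix the following in order.

1. Choose $\kappa_0>0$ so that for $|z|,|\kappa|\le\kappa_0$ we have (2), and for real $|\kappa|\le\kappa_0$ we have $1-\omega'\asymp\kappa^2$ and $\omega'\ge\frac12$.
2. Put $\nu_0=\frac12\big(\kappa_0/2-\omega(\kappa_0/2)\big)$.
3. Choose $0<\tau_0\le\nu_0/8$ so that $H(\kappa)$ has no spectrum in $[-5\tau_0,5\tau_0]$ when $\operatorname{dist}(\kappa,2\pi\mathbb Z)\ge\nu_0/2$.
4. Choose a real even $\chi\in C_c^\infty(-4\tau_0,4\tau_0)$ equal to $1$ on $[-3\tau_0,3\tau_0]$.

Finally set
$$\rho=\tfrac12\sqrt\beta,\qquad \delta=e^{-\rho\tau_0/\varepsilon},\qquad\theta=t-\sigma x,\qquad y=\varepsilon\theta.$$
The Fourier variables dual to $\theta$ and $y$ are $\tau$ and $\xi$. We write $(f,g)=\iint_{\mathbb T\times\mathbb R}f\cdot g\,dx\,dy$ for the bilinear pairing.

## 3. The virtual solitons

Let $\mathcal A$ be the Banach algebra of real functions on $\mathbb T\times\mathbb R$ with norm
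$$\|f\|_{\mathcal A}=\sum_{j\le8}\int e^{2\rho|\xi|}\,\|\partial_\xi^j\hat f(\cdot,\xi)\|_{H^4(\mathbb T)}\,d\xi.$$
We use the same notation for vectors and matrices. Elements of $\mathcal A$ satisfy $|\partial_x^i\partial_y^jf|\le C_j\langle y\rangle^{-8}\|f\|_{\mathcal A}$ for $i\le3$. Since $\hat Q$ is a multiple of $\xi/\sinh(\pi\sqrt\beta\,\xi)$, we have $Q\in\mathcal A$.

Put $N=\nabla_UW-A_0U$ and $n_\varepsilon(f)=\varepsilon^{-4}N(x,\varepsilon^2f)$. This map is analytic in $(\varepsilon,f)$ near $(0,Qe)$, with values in $\mathcal A$. Let $M_\varepsilon$ be the Fourier multiplier
$$M_\varepsilon(\xi)=\varepsilon^2\chi(\varepsilon\xi)R(i\varepsilon\xi,\sigma\varepsilon\xi).$$
It preserves real functions and is symmetric for $(\cdot,\cdot)$.

**Proposition 3.** For small $\varepsilon$ there is $f_\varepsilon\in\mathcal A$ with
$$f_\varepsilon+M_\varepsilon n_\varepsilon(f_\varepsilon)=0,\qquad f_\varepsilon\to f_0:=Qe\ \text{ in }\mathcal A. \tag{4}$$
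The residual $r=\partial_t\nabla_UW(x,U^\varepsilon)+J\partial_xU^\varepsilon$ satisfies
$$\sum_{i+j\le2}\sup_t\|\partial_x^i\partial_t^jr(t)\|_{L^2\cap L^\infty}\le\delta. \tag{5}$$

*Proof.* Write $\omega(\kappa)=\kappa-\kappa^3\tilde\beta(\kappa)$. The first term of (2) contributes
$$\frac{\chi(\varepsilon\xi)E_+(\sigma\varepsilon\xi)}{1+\sigma^3\xi^2\tilde\beta(\sigma\varepsilon\xi)}$$
to $M_\varepsilon$. Each $\xi$-derivative of this symbol is uniformly $O(\langle\xi\rangle^{-2})$ and converges locally uniformly. The other terms contribute $O(\varepsilon^2)$ with all derivatives. Hence
$$M_\varepsilon\to M_0:=(1-\beta\partial_y^2)^{-1}E$$
in operator norm on $\mathcal A$. The function $f_0$ solves (4) at $\varepsilon=0$.

Let $V_0=Q\,D_U^3W(x,0)[e,\cdot,\cdot]$, so that $\int_{\mathbb T}e\cdot V_0e=2bQ$. The linearization of (4) at $\varepsilon=0$ is $I+M_0V_0$. The operator $M_0V_0$ is compact by the Kolmogorov–Riesz criterion: $E$ has rank one, convolution with $\hat Q$ is smoothing, and $(1+\beta\xi^2)^{-1}$ decays.

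The $L^2$ kernel of
$$\mathcal L=1-\beta\partial_y^2+2bQ$$
is spanned by $Q'$. So the kernel of $I+M_0V_0$ is spanned by $f_0'$, where $f'=\partial_yf$. By symmetry, its range is annihilated by $g_0=V_0f_0'$. Since $bQ<0$,
$$(f_0',g_0)=\int2bQ\,Q'^2\,dy\neq0. \tag{6}$$

The implicit function theorem therefore solves
$$f+M_\varepsilon n_\varepsilon(f)=\mu f_0',\qquad (g_0,f-f_0)=0,$$
with $(f,\mu)\to(f_0,0)$ as $\varepsilon\to0$. Pair the first equation with $\partial_yn$, where $n=n_\varepsilon(f)$. We have $(f,\partial_yn)=0$ because $N$ is a gradient. We have $(M_\varepsilon n,\partial_yn)=0$ because $M_\varepsilon$ is a symmetric multiplier. Thus $\mu\,(f_0',\partial_yn)=0$. The second factor tends to (6), so $\mu=0$.

In the variables $(x,\theta)$, the Fourier transform of $r$ is $A_0(i\tau-iH(\sigma\tau))\hat U^\varepsilon+i\tau\hat N$. By (4) it equals $i\tau(1-\chi(\tau))\hat N$, which is supported in $|\xi|\ge3\tau_0/\varepsilon$. Since $n_\varepsilon(f_\varepsilon)$ is bounded in $\mathcal A$, (5) follows. ∎

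From now on write
$$A=D_U^2W(x,U^\varepsilon)=A_0+B,\qquad B=\varepsilon^2V_\varepsilon(x,\varepsilon\theta).$$
Then $V_\varepsilon$ is real symmetric and $V_\varepsilon\to V_0$ in $\mathcal A$. In particular, $b_*(\tau)=\|\hat B(\cdot,\tau)\|_{L^\infty}$ satisfies
$$\int e^{2\rho|\tau|/\varepsilon}\,b_*(\tau)\,d\tau\lesssim\varepsilon^2. \tag{7}$$
Differentiating (4) gives
$$M_\varepsilon g_\varepsilon=-f_\varepsilon',\qquad g_\varepsilon:=V_\varepsilon f_\varepsilon'=\partial_y\,n_\varepsilon(f_\varepsilon). \tag{8}$$

## 4. The low-frequency operator

For $\varrho\in\{0,\rho\}$ and $s\in\mathbb Z$, let
$$Z^s_\varrho=\{f:\ e^{-\varrho\langle\xi\rangle}\hat f\in H^s(\mathbb R_\xi;\mathfrak h)\}.$$
These spaces are defined on the Fourier side, where multiplication by $V\in\mathcal A$ means convolution with $\hat V$. Putting all $\xi$-derivatives on $\hat V$ and using Young's inequality gives
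$$\|Vf\|_{Z^4_\varrho}\lesssim\|V\|_{\mathcal A}\|f\|_{Z_\varrho^{-4}}. \tag{9}$$
The norm of a Fourier multiplier from $Z^4_\varrho$ to $Z^{-4}_\varrho$ does not depend on $\varrho$. We denote it by $\|\cdot\|_*$.

**Proposition 4.** Given $C_1$, there is $K$ such that the following holds for small $\varepsilon$. Let $0<\gamma\le C_1\varepsilon^3$ and $|\nu|\le\pi$. Put $\nu_*=\nu/\sigma$ if $|\nu|\le K\varepsilon^3$, and $\nu_*=0$ otherwise. Define
$$M(\xi)=\varepsilon^2\chi(\varepsilon\xi)\,R(\gamma+i\tau,\ \nu+\sigma\tau),\qquad\tau=\varepsilon\xi-\nu_*.$$
Then $I+V_\varepsilon M$ is invertible on both $Z_0^4$ and $Z^4_\rho$, and its inverse has norm $O(\gamma^{-2})$.

The proof occupies this section. Write $z=\gamma+i\tau$ and $\kappa=\nu+\sigma\tau$.

### Step 1. The case $|\nu|>K\varepsilon^3$

We show that $\|M\|_*\lesssim K^{-1/3}+\varepsilon$. For large $K$, (9) and a Neumann series then finish this case.

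If $|\nu|\ge\nu_0$, then $M=O(\varepsilon^2)$ by the choice of $\tau_0$. Otherwise (2) applies, and $R_1$ contributes $O(\varepsilon^2)$.

For the singular terms we use an elementary bound. Let $I$ be an interval of length between $1$ and $4$ centred at $\xi_*$. Let $\Phi$ be real, with $\Phi(\xi_*)=0$, $\Phi'\ge D>0$ and $|\Phi''|\lesssim D$ on $I$. Then
$$\Big|\int_I\frac{G\,d\xi}{\gamma+i\Phi}\Big|\lesssim D^{-1}\|G\|_{H^1(I)}. \tag{10}$$
Indeed, replace $G$ by $G(\xi_*)$, using $|G(\xi)-G(\xi_*)|\le|\xi-\xi_*|^{1/2}\|G'\|_{L^2}$. Then replace $\Phi$ by its linearization, which changes $(\gamma+i\Phi)^{-1}$ by $O(1/D)$. The remaining integral is at most $\pi|G(\xi_*)|/D$.

Let $\Psi_\pm(\kappa)=\kappa/\sigma\mp\omega(\kappa)$. By the choice of $\nu_0$, there are $|\kappa_\pm|\le\kappa_0/2$ with $\Psi_\pm(\kappa_\pm)=\nu/\sigma$. Then
$$z\mp i\omega(\kappa)=\gamma+i\big(\Psi_\pm(\kappa)-\Psi_\pm(\kappa_\pm)\big).$$
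We have $\Psi_+'\asymp\varepsilon^2+\kappa^2$ and $|\Psi_+''|\lesssim|\kappa|$. It follows that $|\kappa_+|\gtrsim K^{1/3}\varepsilon$ and $|z|\lesssim|\kappa|+|\kappa_+|$.

Where $|\kappa-\kappa_+|\ge\varepsilon$, the $+$ term of $M$ is bounded pointwise by
$$\frac{C\varepsilon^2(|\kappa|+|\kappa_+|)}{\varepsilon(\kappa^2+\kappa_+^2)}\lesssim\frac{\varepsilon}{|\kappa_+|}\lesssim K^{-1/3}.$$
On the remaining interval, test against two $H^4$ functions and use (10) with $D\asymp\varepsilon\kappa_+^2$. The numerator $\varepsilon^2\chi zE_+$ is $O(\varepsilon^2|\kappa_+|)$ in $C^1_\xi$, so the same bound results.

For the $-$ term, $\Psi_-'\asymp1$, and the same argument with $D\asymp\varepsilon$ gives $O(\varepsilon)$. This proves the claim. We now fix $K$.

### Step 2. The KdV limit for $|\nu|\le K\varepsilon^3$

Put $\lambda=\varepsilon^{-3}(\gamma-i\nu/\sigma)$. It lies in a fixed closed half-disc $\mathcal D\subset\{\operatorname{Re}\lambda\ge0\}$ centred at $0$. Now $z=\varepsilon^3\lambda+i\varepsilon\xi$ and $\kappa=\sigma\varepsilon\xi$, so $M$ equals
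$$M_\varepsilon(\lambda)=\chi(\varepsilon\xi)\left[\frac{i\xi+\varepsilon^2\lambda}{\lambda+i\Phi_\varepsilon}E_++\varepsilon^2\frac{i\xi+\varepsilon^2\lambda}{\varepsilon^2\lambda+i\tilde\Phi_\varepsilon}E_-+\varepsilon^2R_1\right].$$
Here
$$\Phi_\varepsilon=\frac{\varepsilon\xi-\omega(\sigma\varepsilon\xi)}{\varepsilon^3}\to\Phi_0:=\xi+\beta\xi^3,\qquad\tilde\Phi_\varepsilon=\xi+\frac{\omega(\sigma\varepsilon\xi)}\varepsilon\to2\xi$$
in $C^\infty_{\rm loc}$. On the support of the cutoff, $|\Phi_\varepsilon|\asymp|\Phi_0|$ and $|\tilde\Phi_\varepsilon|\asymp|\xi|$. Set $M_0(\lambda)=i\xi(\lambda+i\Phi_0)^{-1}E$.

We claim that these operator families extend from $\operatorname{Re}\lambda>0$ to $C^2$ functions on $\mathcal D$, and that
$$M_\varepsilon(\cdot)\to M_0(\cdot)\quad\text{in }C^2(\mathcal D;\|\cdot\|_*). \tag{11}$$

Split the symbols by a smooth cutoff at a large fixed $|\xi|$. On the outer part, the symbols and their $\lambda$-derivatives converge uniformly.

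On the inner part, test the first term against two unit vectors of $H^4$ and substitute $s=\Phi_\varepsilon(\xi)$. The result has the form
$$\int\frac{G_\varepsilon(s)+\varepsilon^2\lambda\tilde G_\varepsilon(s)}{\lambda+is}\,ds.$$
The densities are bounded in $H^4$, and $G_\varepsilon\to G_0$ in $H^3$ uniformly over the test vectors. The identity
$$\int\frac{G(s)}{\lambda+is}\,ds=\int_0^\infty e^{-\lambda t}\int e^{-ist}G(s)\,ds\,dt$$
bounds the $C^2(\mathcal D)$ norm of the left side by $C\|G\|_{H^3}$. It also gives a uniform modulus of continuity for the second derivative. The second term is treated in the same way and carries a factor $\varepsilon^2$, as does the third. This proves (11).

Letting $\lambda\downarrow0$ along the reals, dominated convergence shows that $M_\varepsilon(0)$ is the multiplier $M_\varepsilon$ of Section 3.

Define $\mathcal T_\varepsilon(\lambda)=I+V_\varepsilon M_\varepsilon(\lambda)$ for $\varepsilon\ge0$. By (9) and (11), $\mathcal T_\varepsilon\to\mathcal T_0$ in $C^2(\mathcal D)$, as operators on either space $Z^4_\varrho$.

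### Step 3. The limit is invertible for $\lambda\ne0$

The operator $V_0M_0(\lambda)$ is compact. To see this, cut $M_0(\lambda)$ off at $|\xi|\sim L$, which changes it by $O(L^{-2})$. Then use that $E$ has rank one, that $H^{-4}$ with fixed compact support embeds compactly in $H^{-5}$, and that $V_0:Z_\varrho^{-5}\to Z_\varrho^4$ is bounded.

Thus $\mathcal T_0(\lambda)$ is Fredholm of index zero on both spaces. Since $Z_0^4$ is dense in $Z^4_\rho$, passing to the larger space cannot increase the dimension of the cokernel. So the two kernels coincide, and we may work in $Z_0^4$.

Let $\mathcal T_0(\lambda)g=0$, and write $M_0(\lambda)g=-\varphi e$. Then $g=\varphi V_0e$ and
$$\lambda\varphi+\partial_y\mathcal L\varphi=0. \tag{12}$$
If $\lambda=0$, then $\varphi\in L^2$ and $\mathcal L\varphi=0$. So the kernel is spanned by $g_0$.

Suppose $\lambda\neq0$. Then $\varphi$ is bounded and tends to $0$ as $y\to-\infty$. For $\operatorname{Re}\lambda>0$ this holds because $\hat\varphi\in L^1$. For $\operatorname{Re}\lambda=0$, $\hat\varphi$ is an $L^1$ function plus a compactly supported $H^4$ function times $(\xi-\xi_*-i0)^{-1}$, for some real $\xi_*$. The inverse transform of this last factor is bounded and supported in $y\ge0$, which gives the assertion.

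In the variable $X=-y/\sqrt\beta$, equation (12) reads
$$\sqrt\beta\,\lambda\varphi=\partial_X\big(1-\partial_X^2-3\operatorname{sech}^2(X/2)\big)\varphi.$$
For $\operatorname{Re}\lambda\ge0$, the equation $\zeta-\zeta^3=\sqrt\beta\lambda$ has exactly one root $\zeta$ with negative real part. The potential decays exponentially, so the solutions tending to $0$ at $X=+\infty$ form a line. Direct substitution shows that this line is spanned by the classical solution (cf. [PW])
$$\partial_X\big[e^{\zeta X}(\zeta-\tanh(X/2))^2\big].$$
As $X\to-\infty$, this equals $(\zeta(\zeta+1)^2+o(1))e^{\zeta X}$. It is unbounded unless $\zeta=-1$, which forces $\lambda=0$. Hence $g=0$.

Consequently, outside any fixed neighbourhood of $0$ in $\mathcal D$, the inverses $\mathcal T_\varepsilon(\lambda)^{-1}$ are uniformly bounded for small $\varepsilon$.

### Step 4. The double zero at $\lambda=0$ does not split

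By (8) and symmetry, $\mathcal T_\varepsilon(0)g_\varepsilon=0$ and $(f_\varepsilon',\mathcal T_\varepsilon(0)\,\cdot)=0$. By (6), the operator
$$(G,k)\mapsto\big(\mathcal T_\varepsilon(\lambda)G+kg_\varepsilon,\ (f'_\varepsilon,G)\big) \tag{13}$$
on $Z^4_\varrho\times\mathbb C$ is invertible at $\varepsilon=\lambda=0$, and hence uniformly invertible nearby.

Let $(G_\varepsilon(\lambda),k_\varepsilon(\lambda))$ be the preimage of $(0,(f_\varepsilon',g_\varepsilon))$. Then $k_\varepsilon\to k_0$ in $C^2$, $G_\varepsilon(0)=g_\varepsilon$ and $k_\varepsilon(0)=0$.

If $k_\varepsilon(\lambda)\ne0$, then $\mathcal T_\varepsilon(\lambda)$ is invertible. Its inverse sends $h$ to $G-(k/k_\varepsilon)G_\varepsilon$, where $(G,k)$ is the preimage of $(h,0)$ under (13). Therefore
$$\|\mathcal T_\varepsilon(\lambda)^{-1}\|\lesssim|k_\varepsilon(\lambda)|^{-1}. \tag{14}$$

Let a dot denote the $\lambda$-derivative at $0$.

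*First, $\dot k_\varepsilon=0$.* Differentiate the defining equation and pair with $f_\varepsilon'$. This gives
$$(f_\varepsilon',g_\varepsilon)\,\dot k_\varepsilon=-(g_\varepsilon,\dot M_\varepsilon g_\varepsilon).$$
The right side is real, because $M_\varepsilon(\lambda)$ preserves real functions for real $\lambda$.

It is also purely imaginary. Indeed, $\hat g_\varepsilon=i\xi\hat n$ by (8). The symbol of $\partial_\lambda M_\varepsilon(\lambda)$ is $O(\xi^{-2})$ near $\xi=0$, uniformly for small $\lambda\ge0$. So we may differentiate under the Plancherel integral. For $\tau\ne0$ the operator
$$\partial_zR(i\tau,\sigma\tau)=iH(\tau-H)^{-2}A_0^{-1},\qquad H=H(\sigma\tau),$$
is skew-adjoint on $\mathfrak h$, so the integrand is purely imaginary. Hence $\dot k_\varepsilon=0$ for $\varepsilon>0$, and by continuity also for $\varepsilon=0$.

*Second, $\ddot k_0\neq0$.* Write $M_0(\lambda)G_0(\lambda)=-\varphi(\lambda)e$. Then $\varphi(0)=Q'$ and
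$$(\lambda+\partial_y\mathcal L)\varphi(\lambda)=k_0(\lambda)\,\partial_y(2bQQ'). \tag{15}$$
Pairing with $Q$ and using $\mathcal LQ'=0$ gives
$$\lambda\int Q\varphi(\lambda)\,dy=-(f_0',g_0)\,k_0(\lambda). \tag{16}$$
We have $\dot\varphi\in L^2$, because $\dot M_0g_0=-(1-\beta\partial_y^2)^{-2}(bQ^2)e$. Differentiating (15) therefore gives $\mathcal L\dot\varphi=-Q$. Hence $\dot\varphi=Q+\frac12yQ'$ modulo $Q'$, and
$$\int Q\dot\varphi\,dy=\tfrac34\int Q^2\,dy\ne0.$$
By (16), $\ddot k_0\neq0$.

Taylor's formula now gives $|k_\varepsilon(\lambda)|\gtrsim|\lambda|^2$ on a fixed neighbourhood of $0$ in $\mathcal D$. Since $|\lambda|\ge\gamma$, (14) and Step 3 complete the proof of Proposition 4. ∎

## 5. The linear estimate

Let $\mathcal X=H^{-1/2}(\mathbb R_t;L^2(\mathbb R_x))$. Its norm corresponds to wave action, that is, energy divided by frequency. Define
$$L_\gamma Y=(\partial_t+\gamma)(AY)+J\partial_xY.$$

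**Proposition 5.** Let $\delta^{1/5}\le\gamma\le1$, and let $F\in L^2(\mathbb R^2)$ vanish for $t<0$. The solution of $L_0Y=F$ that vanishes for $t<0$ satisfies
$$\|e^{-\gamma t}Y\|_{\mathcal X}\lesssim\gamma^{-5}\|e^{-\gamma t}F\|_{\mathcal X}.$$

*Proof.* **Step 1: reduction to an a priori estimate.** Call an operator *causal* if it preserves support in $t\ge0$. Since $A_t=O(\varepsilon^3)$, the standard energy estimate shows that for $\gamma\ge C\varepsilon^3$ the operator $L_\gamma$, with maximal domain in $L^2(\mathbb R^2)$, has a causal inverse of norm $O(1/\gamma)$.

The operator $\Lambda=(1+\partial_t)^{-1/2}$ is an isometry from $\mathcal X$ onto $L^2$, and $\Lambda^{\pm1}$ are causal. Its symbol satisfies
$$\langle\tau\rangle\,|\Lambda(\tau)/\Lambda(\tau')-1|\le|\tau-\tau'|.$$
By (7), $\Lambda L_\gamma\Lambda^{-1}-L_\gamma$ is therefore a causal operator of norm $O(\varepsilon^3)$ on $L^2$. So there is $C_1$ such that, for $C_1\varepsilon^3\le\gamma\le1$, $L_\gamma$ has a causal inverse on $\mathcal X$ of norm $O(1/\gamma)$.

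It remains to prove that
$$\|Y\|_{\mathcal X}\lesssim\gamma^{-5}\|F\|_{\mathcal X}\quad\text{if } Y,F\in\mathcal X,\quad L_\gamma Y=F,\quad \delta^{1/5}\le\gamma\le C_1\varepsilon^3. \tag{17}$$
Indeed, $L_\gamma-L_{\gamma'}=(\gamma-\gamma')A$ is bounded and causal. Given (17), finitely many Neumann series continue the causal inverse down to $\gamma=\delta^{1/5}$. Injectivity of $L_1$ then identifies $e^{\gamma t}L_\gamma^{-1}e^{-\gamma t}F$ with the solution in the proposition.

To prove (17), pass to the variables $(x,\theta)$ and apply the Bloch transform
$$Y\mapsto\sum_{j\in\mathbb Z}e^{i\nu(x+j)}Y(x+j,\theta),\qquad|\nu|\le\pi.$$
It is unitary up to a constant and commutes with $A$. It therefore suffices to treat each $\nu$ separately, in the norm $\|Y\|^2=\int\langle\tau\rangle^{-1}|\hat Y|_{\mathfrak h}^2\,d\tau$. With $g=BY$, $z=\gamma+i\tau$ and $\kappa=\nu+\sigma\tau$, the equation becomes
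$$A_0(z-iH(\kappa))\hat Y+z\hat g=\hat F. \tag{18}$$
Thus
$$\hat Y=\hat Y_F-R(z,\kappa)\hat g,\qquad|\hat Y_F|_{\mathfrak h}\lesssim\gamma^{-1}|\hat F|_{\mathfrak h}. \tag{19}$$

**Step 2: low frequencies.** Use the variable $\xi=(\tau+\nu_*)/\varepsilon$ of Proposition 4, normalizing the dilation to preserve $L^2$ norms. Multiply (19) by $\chi(\varepsilon\xi)$ and apply $B$. This gives
$$(I+V_\varepsilon M)g=\varepsilon^2V_\varepsilon(h_1+h_2),\qquad\hat h_1=\chi\hat Y_F,\quad\hat h_2=(1-\chi)\hat Y.$$
Here $g\in Z^4_\rho$ by (9). Since $\hat h_2$ is supported in $|\varepsilon\xi|\ge3\tau_0$,
$$\|h_1\|_{Z^0_0}\lesssim\gamma^{-1}\|F\|,\qquad\|h_2\|_{Z^0_\rho}\lesssim\delta^3\|Y\|.$$
Apply Proposition 4 in $Z_0^4$ to the first term and in $Z_\rho^4$ to the second. We obtain $g=g^{(1)}+g^{(2)}$ with
$$\|g^{(1)}\|_{Z_0^4}\lesssim\gamma^{-3}\|F\|,\qquad\|g^{(2)}\|_{Z^4_\rho}\lesssim\gamma^{-2}\delta^3\|Y\|.$$

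On $|\tau|\le\tau_0$ we have $e^{\rho\langle\xi\rangle}\lesssim\delta^{-2}$ and $\|R\|\lesssim1/\gamma$. Hence (19) yields
$$Y_{\rm low}:=\|\hat Y\|_{L^2(|\tau|\le\tau_0;\,\mathfrak h)}\lesssim\gamma^{-4}\|F\|+\gamma^{-3}\delta\|Y\|. \tag{20}$$

**Step 3: wave action.** For almost every $\tau$, (18) gives $\hat Y(\tau)\in H^1(\mathbb T)$. Pair (18) with $\hat Y$ and take real parts:
$$\gamma(A_0\hat Y,\hat Y)_{\mathfrak h}+\gamma\operatorname{Re}(\hat g,\hat Y)_{\mathfrak h}=\tau\operatorname{Im}(\hat g,\hat Y)_{\mathfrak h}+\operatorname{Re}(\hat F,\hat Y)_{\mathfrak h}.$$
Let $m(\tau)=\max(-1,\min(1,\tau/\tau_0))$ and $m_L=m\cdot\min(1,L/|\tau|)$ for $L\ge1$. Multiply by $m_L/\tau$ and integrate.

The second term on the left is $O(\gamma\varepsilon^2\|Y\|^2)$. Since $B$ is real symmetric, the first term on the right is bounded by a constant times
$$\iint|m_L(\tau)-m_L(\tau')|\,b_*(\tau-\tau')\,|\hat Y(\tau)|_{\mathfrak h}|\hat Y(\tau')|_{\mathfrak h}\,d\tau\,d\tau'. \tag{21}$$
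From $|m_L|\le1$ and $|m_L'|\lesssim\langle\tau\rangle^{-1}$ we get
$$|m_L(\tau)-m_L(\tau')|\lesssim\langle\tau-\tau'\rangle\langle\tau\rangle^{-1/2}\langle\tau'\rangle^{-1/2}.$$
So we may let $L\to\infty$ by dominated convergence.

With $m$ in place of $m_L$, the integrand of (21) vanishes outside two regions.

- One of $|\tau|,|\tau'|$ is at most $\tau_0$. This contributes $O(Y_{\rm low}\|Y\|)$.
- Both exceed $\tau_0$ and the signs are opposite. Then $|\tau-\tau'|=|\tau|+|\tau'|\ge2\tau_0$, and by (7) this contributes $O(\delta\|Y\|^2)$.

Since $m/\tau\asymp\langle\tau\rangle^{-1}$, we conclude from (20) that
$$\gamma\|Y\|\lesssim\|F\|+Y_{\rm low}+\delta\|Y\|\lesssim\gamma^{-4}\|F\|+\gamma^{-3}\delta\|Y\|.$$
The last term is absorbed because $\gamma^{-4}\delta\le\delta^{1/5}$. This proves (17). ∎

## 6. Proof of Theorem 1

System (1) is symmetric hyperbolic for small $U$. By the standard local theory [K], it is locally well posed in $H^2$ and higher regularity persists. A solution continues as long as it stays small in $L^\infty$ and bounded in $H^2$. By approximation, it suffices to prove the estimate for smooth data.

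Let $U=U^\varepsilon+Y$ be a solution on $[0,T']$ with $T'\le T$. Put
$$\eta=\eta_0+\delta,\qquad X_j=\eta+\sup_{[0,T']}\|Y\|_{H^j}\quad(j=0,1,2).$$
Assume for now that $TX_2$ is at most a small constant, and that $T\le\delta^{-1/21}$.

### Step 1. The highest derivatives

With $\tilde A=D_U^2W(x,U)$, we have
$$\tilde AY_t+JY_x=-r-(\tilde A-A)U_t^\varepsilon. \tag{22}$$
Put $w=Y_{tt}$. Equation (22), its first derivatives and (5) give
$$\|Y_t\|_{L^2}\lesssim X_1,\qquad\|Y_t\|_{H^1}+\|w\|_{L^2}\lesssim X_2,\qquad\|Y\|_{H^2}\lesssim\|w\|_{L^2}+X_1.$$
They also give $\|w(0)\|_{L^2}\lesssim\eta$. In particular, $Y$, $Y_t$ and $Y_x$ are $O(X_2)$ pointwise.

Differentiating (22) once and twice in $t$ gives
$$\tilde Aw+JY_{tx}=G_1,\qquad\tilde Aw_t+Jw_x=O\big((|U^\varepsilon_t|+X_2)|w|\big)+G_2, \tag{23}$$
where $\|G_1\|_{L^2}+\|G_2\|_{L^2}\lesssim X_1$.

Choose $s_\pm>0$ and vectors $e_\pm$, smooth in $(x,U)$, such that
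$$\tilde Ae_\pm=\pm s_\pm Je_\pm,\qquad e_\pm\cdot Je_\pm=\pm1,\qquad e_+\cdot Je_-=0.$$
At $U=0$ they are $s_\pm=\sqrt a$ and $e_\pm=(a^{-1/4},\pm a^{1/4})/\sqrt2$. The normalization forces $\det(e_+,e_-)=-1$.

Write $w=w_+e_++w_-e_-$, and take the scalar product of the second equation in (23) with $e_\pm$. Since $e_\pm\cdot J\partial_xe_\pm=0$,
$$(s_\pm\partial_t\pm\partial_x)w_\pm\pm k\,w_\mp=O\big((|U_t^\varepsilon|+X_2)|w|+|G_2|\big). \tag{24}$$
Here $k$ is $e_+\cdot J\partial_xe_-$ computed along $U^\varepsilon$. It is bounded in $C^1$, and differs by $O(X_2)$ from the same quantity computed along $U$.

Because $a$ is not constant, $\int_{\mathbb T}\sqrt a<1$. Hence $\Gamma=\sigma/\int_{\mathbb T}\sqrt a$ exceeds $1$ by a fixed amount. This says that the pulse is slower than the characteristics. Define
$$\vartheta=t-\Gamma\int_0^x\sqrt a,\qquad P_\pm=\exp(\pm\arctan\varepsilon\vartheta).$$
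The difference $\vartheta-\theta$ is bounded, so $|U^\varepsilon_t|\lesssim\varepsilon^3\langle\varepsilon\vartheta\rangle^{-2}$. On the other hand,
$$(s_\pm\partial_t\pm\partial_x)P_\pm=\varepsilon\langle\varepsilon\vartheta\rangle^{-2}(\pm s_\pm-\Gamma\sqrt a)P_\pm\le-c\,\varepsilon\langle\varepsilon\vartheta\rangle^{-2}.$$

Consider the energy $\mathcal E=\sum_\pm\int P_\pm s_\pm w_\pm^2\,dx\asymp\|w\|_{L^2}^2$. In its derivative, the negative term above absorbs all terms of size $|U_t^\varepsilon||w|^2$. Thus (24) gives
$$\frac{d\mathcal E}{dt}\le-2\int k(P_+-P_-)w_+w_-\,dx+C(X_1X_2+X_2^3). \tag{25}$$

The product $w_+w_-$ is a null form. Write $Y_t=(\phi,\psi)$. The first equation in (23) gives
$$\partial_t(\phi\psi_x)-\partial_x(\phi\psi_t)=\det(w,Y_{tx})=-(s_++s_-)w_+w_-+O(|w||G_1|).$$
The coefficient $k(P_+-P_-)/(s_++s_-)$ is bounded in $C^1$. Integrating by parts, the time integral of the first term on the right of (25) is therefore $O(TX_1X_2)$.

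It follows that $X_2^2\lesssim TX_1X_2+TX_2^3$, and so $X_2\lesssim TX_1$. Interpolation gives $X_1\lesssim(X_0X_2)^{1/2}$. Hence
$$X_2\lesssim T^2X_0. \tag{26}$$

### Step 2. The $L^2$ norm

We have
$$L_0Y=-r-\partial_t\big[\nabla_UW(x,U)-\nabla_UW(x,U^\varepsilon)-AY\big].$$
So $Z=Y-Y(0)$ has zero initial value, and $\|L_0Z(t)\|_{L^2}\lesssim\eta+X_2^2$ on $[0,T']$. Extend this forcing by zero, and extend $Z$ by solving the linear equation. Proposition 5 with $\gamma=1/T$ gives
$$\|e^{-t/T}Z\|_{\mathcal X}\lesssim T^{11/2}(\eta+X_2^2).$$

Let $0<\ell\le\min(1,T')$. Given $t\in[0,T']$, average $Z$ against a smooth bump of integral one, supported in a subinterval of $[0,T']$ of length $\ell$ that contains $t$. The bump has $H^{1/2}$ norm $O(1/\ell)$, and the average differs from $Z(t)$ by $O(\ell X_2)$ in $L^2$. Therefore
$$X_0\lesssim\eta+\ell X_2+\ell^{-1}T^{11/2}(\eta+X_2^2).$$
If $T'<\ell\le1$, this inequality follows directly by integrating $Y_t$.

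Take $\ell$ to be a small multiple of $T^{-2}$ and use (26). We obtain, with a constant $C_2\ge1$,
$$X_2\le C_2T^{10}(\eta+X_2^2). \tag{27}$$

### Step 3. Conclusion

Choose $c\le\rho\tau_0/21$ small. Under the hypotheses of the theorem, $T\le\delta^{-1/21}$, and $T^{20}\eta\le c+\delta^{1/21}$ is small.

At $T'=0$ we have $X_2\le2\eta$. As long as $X_2\le3C_2T^{10}\eta$, the quantity $TX_2$ is small and $X_2^2\le\eta$. Then (27) improves the bound to $X_2\le2C_2T^{10}\eta$. By continuity and the continuation criterion, the solution exists on $[0,T]$ and obeys this bound. Finally, $2C_2T^{10}\delta\le e^{-c/\varepsilon}$ for small $\varepsilon$. ∎

## 7. Proof of Theorem 2

We use the characteristic method of Lax [L] and John [J] in a thin strip. The normalization of Section 1 only rescales (E) by constants, so we work directly with (E).

Let $s(x,p)=\sqrt{-v_p}$ and $q_\pm=s^{1/2}p_t\pm s^{-1/2}u_t$. Put $k=s_x/(2s)$ and $h=-s_p/(2\sqrt s)>0$, where $s_x$ is taken at fixed $p$. Differentiating (E) in $t$ gives
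$$(s\partial_t\pm\partial_x)q_\pm=\pm kq_\mp+h(q_\pm^2+2q_+q_-), \tag{28}$$
$$\partial_t(sq_+)+\partial_xq_+=kq_-+hq_+q_-. \tag{29}$$

Let $m=\eta^4$, $\ell=\eta^6$ and $T_0=C_0/m$, with $C_0$ a large constant. Approximate $U^\varepsilon(\cdot,0)$ within $\eta$ in $H^2$ by a function in $C_c^\infty$. Add the bump
$$p-p_*=m\ell\,\phi\big((x-x_0)/\ell\big),\qquad u=s(x_0,p_*)(p-p_*),\qquad0\ne\phi\in C_c^\infty(-1,0).$$
Its $H^2$ norm is $O(m\ell^{-1/2})=O(\eta)$. Take $x_0$ so large that, by finite propagation speed, the two parts cannot interact before time $T_0$.

On the bump we have initially $q_+=O(m)$ and $q_-=O(m\ell)$. Moreover $q_+\ge cm$ at some point.

Suppose the lifespan exceeds $T_0$. Let $\Omega$ be the strip between the forward characteristics issuing from $x_0-\ell$ and $x_0$, up to time $T_0$. The gas is at rest on its right boundary. We claim that, for a large constant $K$ and small $\eta$,
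$$|q_-|\le Km\ell\ \text{ in }\Omega,\qquad\text{and }\Omega\text{ has width at most }K\ell. \tag{30}$$

Assume (30) up to some time. By (29),
$$\partial_t(s|q_+|)+\partial_x|q_+|\le CKm\ell(1+|q_+|),$$
and there is no flux through the sides of $\Omega$. We have $\ell T_0\to0$ as $\eta\to0$. Green's formula and Gronwall's inequality therefore bound the integral of $|q_+|$ by $Cm\ell$, both on horizontal sections of $\Omega$ and on arcs of left-moving characteristics in $\Omega$. Here $C$ does not depend on $K$ once $\eta$ is small.

Integrate the equation for $q_-$ along such an arc, starting from the right boundary or from $t=0$. This gives $|q_-|\le Cm\ell$.

Integrating $p_x=-u_t$ across the strip gives $|p-p_*|\le Cm\ell$. In the coordinate $\int s(x,p_*)\,dx$, both sides of $\Omega$ thus have speed $1+O(m\ell)$. So the width is at most $C(1+C_0)\ell$. For large $K$ these bounds improve (30), which proves the claim.

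Now follow the forward characteristic from a point where $q_+\ge cm$. Since $\ell\ll m$, (28) and (30) give $dq_+/dt\ge c'q_+^2$, with $c'>0$ independent of $K$ and $C_0$. Hence $q_+$ blows up by time $1/(cc'm)$. Choosing $C_0>1/(cc')$ gives a contradiction. ∎
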